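\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\e}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bb}{\mathbf}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\DeclareMathOperator{\rk}{rk}

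\begin{document}

\title{Polynomials in the binary digits of polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an integer polynomial of any positive degree. We show that no polynomial of bounded degree over $\FF_2$ can distinguish the binary digits of $P(n)$, or of $P(p)$ with $p$ prime, from independent random bits, once an arbitrarily small proportion of the digits is discarded at each end. The error term saves a power. For polynomials of large rank, no digits need to be discarded.

As an application, we asymptotically count the values of $P$, at integers and at primes, whose middle digits satisfy a given system of polynomial equations.
\end{abstract}

\maketitle

\section{Introduction}

Write $x_j = \floor{x/2^j} \bmod 2$ for the binary digits of an integer $x$. By a \emph{digit polynomial} we mean a multilinear polynomial $Q$ over $\FF_2$ in the variables $x_j$, and we put $\chi_Q(x) = (-1)^{Q(x_0,x_1,\dots)}$. The best known examples are the Thue-Morse and Rudin-Shapiro sequences,
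$$
t(x) = (-1)^{\sum_j x_j}, \qquad r(x) = (-1)^{\sum_j x_j x_{j+1}}.
$$
Functions of this kind are expected to behave on arithmetically defined sets much as they do on all integers.

For linear $Q$, the subject goes back to Gelfond \cite{Gel}, who asked about the sum of digits of primes and of polynomial values. Mauduit and Rivat dealt with the primes \cite{MR10}. They also proved the bound
\begin{equation}\label{eq:Gelfond}
\EE_{n<N} t(P(n)) = O(N^{-c})
\end{equation}
for $P(n) = n^2$ \cite{MR09}. Spiegelhofer \cite{Spi23} obtained \eqref{eq:Gelfond} for $P(n)=n^3$, and Drmota and Rivat \cite{DR} treated squares of primes. For general $P$, the analogue of \eqref{eq:Gelfond} is available in bases which are large in terms of the degree \cite{DMR11, DMR26}. A key input in \cite{Spi23} is the theorem of Konieczny \cite{Kon} that the Gowers norms of $t$ and $r$ decay like a power. That theorem was later extended to $q$-multiplicative sequences \cite{FK} and to automatic sequences \cite{BKM}.

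The study of general digit polynomials was proposed by Kalai \cite{Kal}, in the context of the M\"obius function. His question was answered for linear $Q$ by Green \cite{Gre} and Bourgain \cite{Bou}. It led to the results of Mauduit and Rivat on $r$ and its generalisations along primes \cite{MR15} and along squares \cite{MR18}; see also \cite{Mul}. These works depend on a carry property, which reflects the fact that only nearby digits interact. A general digit polynomial, even a quadratic one, has no such property.

In a different direction, Bassily and K\'atai \cite{BK} showed that any bounded number of digits of $P(n)$, or of $P(p)$, are asymptotically independent and uniform, provided that they stay away from the two ends of the expansion. Some such proviso is needed: a square has $x_1 = 0$, and its leading digits are biased.

Here, we show that the middle digits, taken all together, pass every polynomial test of bounded degree. Throughout, $P \in \ZZ[x]$ is a fixed polynomial of degree $d \geq 1$ with $P(\NN_0) \subset \NN_0$. We let $L$ denote the number of binary digits of $\max_{n<N} P(n)$, so that $2^L \asymp N^d$.

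\begin{alphatheorem}\label{thm:A}
For any $D \in \NN$ and $0 < \e \leq 1/4$ there exists $c = c(P,D,\e) > 0$ such that
$$
\EE_{n<N} \chi_Q(P(n)) = \EE_{x<2^L} \chi_Q(x) + O(N^{-c})
$$
and
$$
\EE_{p<N} \chi_Q(P(p)) = \EE_{x<2^L} \chi_Q(x) + O(N^{-c}),
$$
uniformly over all digit polynomials $Q$ of degree at most $D$ in the variables $x_j$ with $\e L \leq j < (1-\e)L$.
\end{alphatheorem}

In the language of complexity theory, raising to the $d$-th power is a pseudorandom generator for polynomials of bounded degree. It stretches its input by a factor close to $d$, and its error is exponentially small in the number of digits. We are not aware of such a statement in the literature even for $P(n) = n^2$ and $D = 2$.

The power saving allows us to impose a number of conditions proportional to the number of digits.

\begin{corollary}\label{cor:systems}
There exists $c = c(P,D,\e) > 0$ with the following property. Let $Q_1,\dots,Q_R$ be as in Theorem \ref{thm:A}, with $R \leq cL$, and let $\beta$ be the proportion of $x < 2^L$ at which they all vanish. Then the proportion of $n<N$ such that they all vanish at $P(n)$ is $(1+O(N^{-c}))\beta$. The same holds if $n$ is restricted to the primes.
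\end{corollary}

Polynomials which involve all of the digits can be handled under the usual non-degeneracy condition.

\begin{definition}
Let $Q$ have degree at most $D$. For $D \geq 2$, the (analytic) \emph{rank} of $Q$ is
$$
\rk_D(Q) = -\log_2 \EE_{h_1,\dots,h_D \in \FF_2^L} (-1)^{\partial_{h_1}\cdots\partial_{h_D} Q},
$$
where $\partial_h Q(x) = Q(x \oplus h) + Q(x)$ and $\oplus$ denotes addition in $\FF_2^L$. For $D = 1$, we let $\rk_1(Q)$ be the number of variables which occur in $Q$.
\end{definition}

\begin{alphatheorem}\label{thm:B}
For any $D \in \NN$ and $\delta > 0$ there exists $c = c(P,D,\delta) > 0$ such that
$$
\EE_{n<N} \chi_Q(P(n)) = O(N^{-c}), \qquad \EE_{p<N} \chi_Q(P(p)) = O(N^{-c}),
$$
uniformly over all digit polynomials $Q$ of degree at most $D$ in $x_0,\dots,x_{L-1}$ with $\rk_D(Q) \geq \delta L$.
\end{alphatheorem}

For instance, one may take $Q = \sum_{j < L/2} x_j x_{L-1-j}$, which pairs each digit with its mirror image. One may also let $Q$ count, modulo $2$, the occurrences of a pattern of length $D$ which begins with $\mathtt{1}$. In that case the leading part of $Q$ is $\sum_j x_j x_{j+1} \cdots x_{j+D-1}$. Setting every $(D+1)$-st variable to zero leaves $\gg L$ monomials in disjoint sets of variables, so $\rk_D(Q) \gg L$. In particular, $t$, $r$ and the other pattern counting sequences from \cite{Kon} satisfy \eqref{eq:Gelfond} for every $P$, at integers and at primes.

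The proof has two parts. In Section \ref{sec:values} we cut the expansion of $P(n)$ into windows, and consider products of arbitrary functions, each depending on a few windows. We show that the average of such a product is controlled by a Gowers norm of a single factor. The plan of removing windows one at a time until only a Gowers norm remains is due to Spiegelhofer \cite{Spi20, Spi23}, building on \cite{MR09, MR10}. For large $d$ it meets an obstacle. Each removal imposes conditions on the digits of the Taylor coefficients of $P$, and these conditions soon outnumber the digits of $n$. We make most of the conditions coincide, using a construction of Haight \cite{Hai73, Hai84} and Ruzsa \cite{Ruz} of sets with many differences and few multiple sums. In Section \ref{sec:digits} we show that a digit polynomial with a large Gowers norm can be exchanged for one of lower degree, and we deduce the theorems.

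\subsection*{Notation}
We put $[N] = \{0,\dots,N-1\}$, $e(\theta) = e^{2\pi i\theta}$ and $\nu = \log_2 N$. The distance from $\theta \in \RR$ to $\ZZ$ is $\norm{\theta}$. The letter $p$ denotes a prime, and $\lambda$ is the leading coefficient of $P$. We always assume that $N$ is large in terms of all fixed parameters, on which implied constants may depend.

On $\ZZ/M\ZZ$ we write $\hat g(\theta) = \EE_x g(x)e(-\theta x)$ for $\theta \in M^{-1}\ZZ/\ZZ$, and similarly on products of cyclic groups. The \emph{Fourier norm} of $g$ is $\sum_\theta \abs{\hat g(\theta)}$. It is submultiplicative, and it is $O(\log M)$ when $g$ is the indicator function of an interval.

\section{Polynomial values}\label{sec:values}

The aim of this section is a generalised von Neumann theorem for the digits of $P(n)$. Given $\rho \in \NN$, put $G = \ZZ/2^\rho\ZZ$ and $J = \lceil L/\rho \rceil$. The \emph{window} with index $j$ of an integer $x$ is
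$$
x^{(j)} = \floor{x/2^{j\rho}} \bmod 2^\rho \in G.
$$
For $E \subset [J]$ we write $x^{(E)} = (x^{(j)})_{j \in E}$. An index $j$ is \emph{$\e$-central} if $\e\nu \leq j\rho \leq (d-\e)\nu$.

Let $F \colon G^E \to \RR$, and let $\bb s = (s_j)_{j \in E} \in \NN_0^E$ with $\abs{\bb s} = \sum_j s_j \geq 1$. Writing $\Delta_h F(x) = F(x)F(x+h)$, we define
$$
A_{\bb s}(F) = \EE_{h_1,\dots,h_{\abs{\bb s}}} \ \EE_{x \in G^E} \Delta_{h_1} \cdots \Delta_{h_{\abs{\bb s}}} F(x),
$$
where for each $j$, exactly $s_j$ of the increments range over the $j$-th coordinate copy of $G$. Averaging over one increment first shows that $A_{\bb s}(F) \geq 0$. For $\abs{E} = 1$, this quantity is a power of a Gowers norm of $F$.

We will use the box form of the Cauchy-Schwarz inequality. Let $\bb y = (y_u)_{u \in U}$ range over a product of finite sets, and for each $u$ let $\psi_u$ be a $1$-bounded function which does not depend on $y_u$. Then, for any function $\Psi$,
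\begin{equation}\label{eq:box}
\Big| \EE_{\bb y} \Psi(\bb y) \prod_{u \in U} \psi_u(\bb y) \Big|^{2^{\abs U}}
\leq \EE_{\bb y^0, \bb y^1} \prod_{\omega \in \{0,1\}^U} \mathcal{C}^{\abs\omega} \Psi\big( (y_u^{\omega_u})_{u} \big),
\end{equation}
where $\mathcal C$ is complex conjugation. Suppose that the $y_u$ range over $G$ and are divided into groups of sizes $s_j$. If $\Psi$ is obtained from $F$ by substituting for the $j$-th argument a constant plus the sum of the $j$-th group, then the right hand side of \eqref{eq:box} equals $A_{\bb s}(F)$.

Finally, for $f \colon \ZZ \to \RR$ we put
$$
\norm{f}_* = \max\Big( \big|\EE_{n<N} f(P(n))\big|,\ \big|\EE_{p<N} f(P(p))\big|,\ \big|\EE_{x<2^L} f(x)\big| \Big).
$$

\begin{proposition}\label{prop:vN}
Fix $\tau \in \NN$ and $0 < \e \leq 1/4$. For every sufficiently large $K$ there exists $c > 0$ such that the following holds whenever $K \leq \nu/\rho \leq 2K$. Let
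$$
f(x) = \prod_{E \subset [J],\ \abs{E} \leq \tau} F_E\big(x^{(E)}\big), \qquad F_E \colon G^E \to [-1,1].
$$
Let $s$ be the number of factors in this product, and let $E_0$ be a set of exactly $\tau$ indices, all $\e$-central. Then
$$
\norm{f}_* \leq N^{o(1)} \big( A_{(s,\dots,s)}(F_{E_0}) + N^{-1} \big)^{c}.
$$
\end{proposition}

We begin with the combinatorial part of the argument. The next lemma is a variant of the theorem of Haight and Ruzsa, and its proof follows their construction.

\begin{lemma}\label{lem:Haight}
For any $R \in \NN$ and $\delta > 0$ there exist $T \in \NN$ and a map $\phi \colon (\ZZ/T\ZZ)^R \to \ZZ/T\ZZ$ such that the expressions
\begin{equation}\label{eq:Haight}
(\bb x_1)_i - \phi(\bb x_1) - \dots - \phi(\bb x_l), \qquad 1 \leq l \leq d,\quad 1 \leq i \leq R,
\end{equation}
with $\bb x_1,\dots,\bb x_l \in (\ZZ/T\ZZ)^R$, take at most $\delta T$ values in total.
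\end{lemma}

\begin{proof}
We show by induction on $h \leq d$ that $T$ and $\phi$ can be chosen so that the expressions involving at most $h$ distinct vectors take at most $h\delta T/d$ values. For $h = 0$, take $T=1$.

Let $T_0, \phi_0$ be the choice for $h-1$. To each tuple $(l,i,\bb z_1,\dots,\bb z_l)$ with $\bb z_1,\dots,\bb z_l \in (\ZZ/T_0\ZZ)^R$ assign its own prime $p > dT_0$, taking these primes so large that $\sum 1/p \leq \delta/d$. Put $T = T_0 \prod p$, and define $\phi(\bb x)$ by the Chinese remainder theorem as follows. Modulo $T_0$, it is $\phi_0(\bb x \bmod T_0)$. Modulo the prime assigned to $(l,i,\bb z_1,\dots,\bb z_l)$, it is $(\bb x)_i/w$ if $\bb x \equiv \bb z_1 \pmod{T_0}$, and $0$ otherwise. Here $w$ is the number of occurrences of $\bb z_1$ among $\bb z_1,\dots,\bb z_l$.

Consider an expression \eqref{eq:Haight} with at most $h$ distinct vectors, and let $\bb z_1,\dots,\bb z_l$ be their reductions modulo $T_0$. If fewer than $h$ of the reductions are distinct, then the expression lies in a fixed set of density at most $(h-1)\delta/d$. Otherwise, the only vectors which reduce to $\bb z_1$ are the $w$ copies of $\bb x_1$, and the expression is divisible by the corresponding prime $p$. Such residues have density at most $\delta/d$.
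\end{proof}

In the next lemma, $k$ plays the role of $\nu/\rho$. Let $J \leq 2dk$, and let $E_0 \subset [J] \cap [\e k, (d-\e)k]$ have $\tau$ elements. Let $U$ be the set of pairs $u = (E_u, j_u)$ with $E_u \subset [J]$, $\abs{E_u} \leq \tau$ and $j_u \in E_0$. Put $E_u^+ = E_u \cup E_0$.

\begin{lemma}\label{lem:shifts}
There exists $\gamma = \gamma(d,\tau,\e) \in (0,\e/32]$ such that the following holds for any $\delta > 0$ and all sufficiently large real $k$. There are integers $0 \leq a_u \leq \e k/4$, $u \in U$, and a map $b \colon \ZZ \to \{0,1\}$ such that, with
$$
\Pi_l = \{ j - a_{u_1} - \dots - a_{u_l} \ : \ u_1,\dots,u_l \in U,\ j \in E_{u_1}^+ \} \qquad (1 \leq l \leq d),
$$
we have:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\abs{\Pi_l} \leq \delta k$;
\item each element of $\Pi_l$ is at distance at least $2\gamma k$ from both $0$ and $(d - l\e)k$;
\item if $u \in U$ and $j \in E_u^+$, then $b(j - a_u) = 1$ if and only if $j = j_u$.
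\end{enumerate}
\end{lemma}

\begin{proof}
List the elements of $E_u^+$, with repetitions if needed, as a vector $\bb j_u \in \ZZ^{2\tau}$. We apply Lemma \ref{lem:Haight} twice, each time with $R = 2\tau$.

The first application, with density $1/(20d^3)$, produces $T_1$ and $\phi_1$. We regard $\phi_1$ as taking values in $[T_1]$, and the set of values of \eqref{eq:Haight} as a $T_1$-periodic set $S \subset \ZZ$. Put $\gamma = \e/(32T_1)$ and $\ell = \floor{\e k/(8T_1)} \geq 2\gamma k$. For some $v \in [T_1]$ to be chosen, we require that
\begin{equation}\label{eq:coarse}
a_u \in \ell \big( \phi_1(\floor{\bb j_u/\ell}) + v \big) + [\ell].
\end{equation}
Then $0 \leq a_u \leq 2T_1\ell \leq \e k/4$, and each element of $\Pi_l$ lies within $d\ell$ of the set $\ell\,(S - lv)$. Thus (ii) can only fail if, for some $l$, the set $S - lv$ contains one of at most $2(2d+3)$ specified integers. Multiplication by $l$ is at most $d$-to-one modulo $T_1$. Hence at most $2(2d+3)d^2 \cdot T_1/(20d^3) \leq T_1/2$ values of $v$ are excluded, and we fix one of the others.

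The second application, with density $\delta/(4d)$, produces $T_2$ and $\phi_2$. We require that
\begin{equation}\label{eq:fine}
a_u \equiv \phi_2(\bb j_u) \pmod{T_2}.
\end{equation}
Since $\Pi_l \subset [-dk, 2dk]$, this ensures (i) for large $k$.

Neither $T_1$ nor $T_2$ depends on $k$. For each $u$, there are therefore $\gg k$ values of $a_u$ which obey \eqref{eq:coarse} and \eqref{eq:fine}. Among them we can select $\gg k$ for which the sets $E_u^+ - a_u$ are pairwise disjoint. Choose the values of $b$ independently and uniformly at random. The selected values of $a_u$ then satisfy (iii) independently, each with probability at least $4^{-\tau}$. The probability that all of them fail is exponentially small in $k$, while $\abs{U} \ll k^\tau$. Hence some $b$ admits a valid choice of $a_u$ for every $u$.
\end{proof}

It is essential that $\gamma$ does not depend on $\delta$. Property (ii) will give us a fixed power saving in certain exponential sums, and property (i) will make the number of prescribed digits negligible in comparison. We next record three analytic facts of a standard nature.

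\begin{lemma}\label{lem:Weyl}
Let $0 < \sigma < 1$. Let $\varphi$ be a real polynomial of total degree at most $d'$, each of whose variables $v$ ranges over an interval $[V_v]$ with $N^\sigma \leq V_v \leq 4N$. Suppose that $\varphi$ contains a monomial $\alpha v_1 \cdots v_{d'}$, in which variables may repeat, such that
$$
N^{\sigma}/V \leq \abs{\alpha} \leq N^{-\sigma}, \qquad \text{where } V = V_{v_1} \cdots V_{v_{d'}}.
$$
Then $\EE e(\varphi) \ll N^{-c}$ for some $c = c(d',\sigma) > 0$.
\end{lemma}

\begin{proof}
Put $\eta = \sigma^2/(4d')$ and define $\mu$ by $\abs{\alpha} V^\mu = N^\eta$. We have $V \leq N^{2d'}$, $V^\mu \geq N^\sigma$ and $V^{1-\mu} \geq N^{\sigma/2}$, so $\mu \geq \sigma/(2d')$ and $1 - \mu \geq \sigma/(4d')$. Thus the integers $H_i = \lceil V_{v_i}^\mu \rceil$ satisfy $N^{2\eta} \leq H_i \ll V_{v_i} N^{-\eta}$.

For each $i$, shift $v_i$ by some $h_i \in [H_i]$. This changes the average by $O(N^{-\eta})$. The shifted phase is the sum of $C\alpha h_1 \cdots h_{d'}$, where $1 \leq C \leq d'!$, and of terms which each omit some $h_i$. By \eqref{eq:box}, it is enough to bound
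$$
\EE_{\bb h, \bb h'} e\Big( C\alpha \prod_{i} (h_i - h_i') \Big).
$$
Outside an event of probability $O(N^{-\eta/(2d')})$, we have $\abs{h_i - h_i'} \geq H_i N^{-\eta/(2d')}$ for all $i \geq 2$. The coefficient $\beta$ of $h_1$ then satisfies $N^{\eta/2}/H_1 \leq \abs{\beta} \ll N^{-\eta}$, so the average over $h_1$ is $O(N^{-\eta/2})$.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $X = (X_i)$ consist of a bounded number of random integers, and let $1 \leq B \leq B_i \ll L$ be integers. Suppose that $\abs{\EE e(\sum_i \theta_i X_i)} \leq \eta$ whenever $\theta_i \in 2^{-B_i}\ZZ$, $\abs{\theta_i} \leq 2^{-B/4}$, and the $\theta_i$ are not all zero. Let $\Phi \colon \prod_i \ZZ/2^{B_i}\ZZ \to [-1,1]$ have mean $\bar\Phi$ and Fourier norm $C$, and suppose that $\Phi$ does not depend on the lowest $B$ digits of any argument. Then
$$
\EE \Phi(X) = \bar\Phi + O\big( (C + L)(\eta + 2^{-B/4}) \big).
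$$
\end{lemma}

\begin{proof}
Let the $Y_i$ be uniform on $[2^{\floor{B/2}}]$, and independent of each other and of $X$. If $\norm{\theta} > 2^{-B/4}$ then $\EE e(\theta Y_i) \ll 2^{-B/4}$. Hence every non-trivial character has expectation $O(\eta')$ at $X+Y$, where $\eta' = \eta + 2^{-B/4}$. It follows that $\EE\Phi(X+Y) = \bar\Phi + O(C\eta')$.

Moreover, $\Phi(X+Y) = \Phi(X)$ unless $(X_i + Y_i) \bmod 2^B < 2^{B/2}$ for some $i$. This condition defines an interval modulo $2^B$, so by the same reasoning it has probability $O(2^{-B/2} + L\eta')$.
\end{proof}

To treat integers and primes together, we consider averages of two types. Let $0 < \sigma \leq 1/64$, and let $g \colon \ZZ \to \CC$ be $1$-bounded. We denote by $\mathcal T_\sigma(g)$ the largest of the quantities
\begin{align}
& \Big| \EE_{n \in [N_1]} g(Mn) \Big|, && 1 \leq M \leq N^{2\sigma}, \tag{I} \\
& \EE_{m_1,m_2 \in [M]} \Big| \EE_{n \in [N_1]} g(m_1 n) \overline{g(m_2 n)} \Big|, && N^\sigma \leq M \leq N_1, \tag{II}
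\end{align}
where in both cases $M$ and $N_1$ are integers with $N^{1-\sigma} \leq MN_1 \leq 4N$.

\begin{lemma}\label{lem:Vaughan}
Both $\abs{\EE_{n<N} g(n)}$ and $\abs{\EE_{p<N} g(p)}$ are at most $N^{o(1)} (\mathcal T_\sigma(g) + N^{-\sigma})^{1/2}$.
\end{lemma}

\begin{proof}
The first average is of type I. For the second, by partial summation it is enough to bound $\sum_{n<N_0} \Lambda(n) g(n)$ for $N_0 \leq N$. Apply Vaughan's identity \cite[Chapter 13]{IK} with both parameters equal to $N^\sigma$. Up to an error $O(N^{3\sigma})$ and logarithmic factors, we are left with the sum
$$
\sum_{1 \leq M \leq N^{2\sigma}} \ \max_{N_1 \leq 2N/M} \Big| \sum_{n < N_1} g(Mn) \Big|,
$$
which is $\ll NL(\mathcal T_\sigma(g) + N^{-\sigma})$, and with a sum $\sum \alpha_m \beta_n g(mn)$ over $m,n > N^\sigma$, $mn < N_0$, whose coefficients are at most $N^{o(1)}$.

Split the latter sum into dyadic boxes $M/2 \leq m < M$, $N_1/2 \leq n < N_1$, with $MN_1 \leq 4N$. By symmetry we may assume that $M \leq N_1$. Remove the condition $mn < N_0$ by Perron's formula, at the cost of another logarithm. Boxes with $MN_1 < N^{1-\sigma}$ are estimated trivially. For the others, the Cauchy-Schwarz inequality in $n$ gives the bound $N^{1+o(1)} \mathcal T_\sigma(g)^{1/2}$.
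\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vN}]
Put $k = \nu/\rho$ and $A = A_{(s,\dots,s)}(F_{E_0})$. For each $j \in E_0$ there are exactly $s$ elements $u \in U$ with $j_u = j$.

To bound $\EE_{x<2^L} f(x)$, fix the windows outside $E_0$ and write each window in $E_0$ as a sum of $s$ independent uniform elements of $G$. Every $E \neq E_0$ misses an index in $E_0$, so \eqref{eq:box} gives the bound $A^{1/2^{\abs U}}$.

Let $\gamma$ be given by Lemma \ref{lem:shifts}, and put $\sigma = \gamma/(16d)$. By Lemma \ref{lem:Vaughan}, it remains to bound $\mathcal T_\sigma(f \circ P)$. We write both types of average as
$$
\EE_{\bb m} \Big| \EE_{n \in [N_1]} H(\bb m,n) \Big|, \qquad H(\bb m,n) = \prod_i f(P(m_i n)).
$$
In type I there is only the index $i = 1$, and $m_1 = M$ is a constant. In type II we have $i \in \{1,2\}$. Introduce a new variable $q \in [N_2]$, where $N_2 = \floor{N_1 N^{-\e}} \geq N^\sigma$, and expand
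$$
P\big(m_i(n + qz)\big) = \sum_{l=0}^d C_{i,l}(n,q) z^l, \qquad C_{i,l}(n,q) = (m_i q)^l \frac{P^{(l)}(m_i n)}{l!}.
$$
The coefficients $C_{i,l}$ are integers, and $C_{i,l} \ll N^{d - l\e}$ for $n \in [N_1]$.

\emph{Step 1: prescribing the digits of the coefficients.}
Take $a_u$, $b$ and $\Pi_l$ from Lemma \ref{lem:shifts}, with $\delta$ to be chosen shortly. For $1 \leq l \leq d$ put
$$
\Sigma_l = \big( \Pi_l \cap (0, (d-l\e)k) \big) - \{0,1,\dots,l\}.
$$
We may assume that $\gamma k \geq d+2$. By (ii), the windows with indices in $\Sigma_l$ occupy positions in $[B,B_l)$, where
$$
B = \lceil \gamma\nu \rceil, \qquad B_l = \floor{(d - l\e - \gamma)\nu}.
$$
Call $(\bb m,n,q)$ \emph{good} if, for all $i$, all $1 \leq l \leq d$ and all $j' \in \Sigma_l$,
$$
C_{i,l}(n,q)^{(j')} = \begin{cases} b(j') & \text{if } (i,l) = (1,1), \\ 0 & \text{otherwise.} \end{cases}
$$
Let $1/Z$ be the probability of these conditions for uniformly random digits. By (i), we have $Z \leq N^{2d(d+1)\delta}$. Let $W(\bb m,n,q)$ equal $Z$ on good triples and $0$ elsewhere. We claim that, uniformly in $z \in \ZZ$,
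\begin{equation}\label{eq:variance}
\EE_{\bb m,n} \Big| \EE_q W(\bb m, n - qz, q) - 1 \Big|^2 \ll Z^2 N^{-c_1},
\end{equation}
where $c_1 > 0$ depends only on $d$ and $\gamma$.

After expanding the square, we have to compute the probability that one or both of the triples $(\bb m,n-qz,q)$ and $(\bb m,n-q'z,q')$ are good. We apply Lemma \ref{lem:equi} to the integers $C_{i,l}(n-qz,q)$ and $C_{i,l}(n-q'z,q')$ with $l \geq 1$, taken modulo $2^{B_l}$. The relevant functions $\Phi$ are products of boundedly many indicators of intervals in cyclic groups, so they have Fourier norm $N^{o(1)}$. It therefore suffices to obtain a power saving, with exponent depending only on $d$ and $\gamma$, for the phases
$$
\varphi = \sum_{i} \sum_{l=1}^d \big( \theta_{i,l}\, C_{i,l}(n-qz,q) + \theta'_{i,l}\, C_{i,l}(n-q'z,q') \big).
$$
Here the frequencies $\theta_{i,l}, \theta'_{i,l} \in 2^{-B_l}\ZZ$ have size at most $N^{-\gamma/4}$ and are not all zero.

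By symmetry, we may suppose that some $\theta_{i,l}$ is non-zero. For this $i$, take the least such $l$. Note that $C_{i,l'}(n-qz,q)$ is divisible by $q^{l'}$ as a polynomial. In type II, it follows that the coefficient of $m_i^d q^l n^{d-l}$ in $\varphi$ is exactly $\alpha = \lambda\binom{d}{l}\theta_{i,l}$, while $\varphi$ has total degree $2d$. In type I, the coefficient of $q^l n^{d-l}$ is $\alpha = \lambda\binom{d}{l} M^d \theta_{1,l}$, and the total degree is $d$. In both cases, in the notation of Lemma \ref{lem:Weyl},
$$
\abs{\alpha} V \gg 2^{-B_l} (MN_1)^d N^{-l\e} \geq N^{\gamma - d\sigma}, \qquad \abs{\alpha} \ll N^{2d\sigma - \gamma/4} = N^{-\gamma/8}.
$$
Hence Lemma \ref{lem:Weyl} applies, and \eqref{eq:variance} follows. We now fix $\delta$ so small that $Z \leq \min(N^{c_1/4}, N^{\e/4})$. This choice determines how large $K$ has to be.

\emph{Step 2: shifting.}
Let $\bb y \in [2^\rho]^U$, and put
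$$
z = z(\bb y) = \sum_{u \in U} 2^{a_u\rho} y_u.
$$
We may assume that $k \geq 4/\e$, so that $z \ll N^{\e/2}$ and $qz \ll N_1 N^{-\e/2}$. Using \eqref{eq:variance}, insert the factor $\EE_{\bb y} \EE_q W(\bb m, n-qz, q)$ into the average of $H$. Then replace $n$ by $n+qz$, which costs $O(ZN^{-\e/2})$. We obtain
\begin{equation}\label{eq:shifted}
\EE_{\bb m} \Big| \EE_n H(\bb m,n) \Big| \leq \EE_{\bb m,n,q} W(\bb m,n,q) \Big| \EE_{\bb y} H(\bb m, n + qz(\bb y)) \Big| + O(N^{-c_2})
\end{equation}
with $c_2 > 0$. The case $z = 0$ of \eqref{eq:variance} shows that $W$ has mean $O(1)$. Thus the proof will be complete once we show that, for every good triple,
\begin{equation}\label{eq:inner}
\Big| \EE_{\bb y} H(\bb m, n+qz(\bb y)) \Big| \leq N^{o(1)} A^{1/2^{\abs U}}.
\end{equation}

\emph{Step 3: computing the windows.}
Fix a good triple, and write
$$
X_i = P\big(m_i(n+qz(\bb y))\big) = \sum_{l=0}^d \sum_{\bb u \in U^l} X_{i,\bb u},
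$$
where
$$
X_{i,\bb u} = C_{i,l}\, 2^{(a_{u_1} + \dots + a_{u_l})\rho}\, y_{u_1} \cdots y_{u_l}.
$$
For every $j \in [J]$ there is a representation
\begin{equation}\label{eq:term}
X_{i,\bb u} \equiv 2^{j\rho} \xi_{i,j,\bb u} + w_{i,j,\bb u} \pmod{2^{(j+1)\rho}}, \qquad \abs{w_{i,j,\bb u}} < 2 \cdot 2^{j\rho},
\end{equation}
in which the integers $\xi_{i,j,\bb u}$ and $w_{i,j,\bb u}$ depend only on $y_{u_1},\dots,y_{u_l}$. We claim that if $j \in E_u^+$ for some entry $u$ of $\bb u$, then we may take
\begin{equation}\label{eq:xi}
\xi_{i,j,\bb u} = \begin{cases} y_u & \text{if } i = 1,\ \bb u = (u) \text{ and } j = j_u, \\ 0 & \text{otherwise.} \end{cases}
\end{equation}

Indeed, in this situation $j' = j - a_{u_1} - \dots - a_{u_l}$ belongs to $\Pi_l$. If $j' < 0$, then $X_{i,\bb u}$ is divisible by $2^{(j+1)\rho}$. If $j' > (d-l\e)k$, then (ii) gives $\abs{C_{i,l}} < 2^{(j'-l)\rho}$, whence $\abs{X_{i,\bb u}} < 2^{j\rho}$. Neither of these happens in the first case of \eqref{eq:xi}, because $j_u$ is $\e$-central and $0 \leq a_u \leq \e k/4$.

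In the remaining range, the windows $j'-l,\dots,j'$ of $C_{i,l}$ are prescribed. If $(i,l) \neq (1,1)$, then the residue of $C_{i,l}$ modulo $2^{(j'+1)\rho}$ is less than $2^{(j'-l)\rho}$, so we can take $\xi_{i,j,\bb u} = 0$. If $(i,l) = (1,1)$, then this residue is $b(j')2^{j'\rho} + C'$ with $0 \leq C' < 2 \cdot 2^{(j'-1)\rho}$, so we can take $\xi_{i,j,\bb u} = b(j')y_u$. In view of (iii), this proves \eqref{eq:xi}.

Summing \eqref{eq:term} over $\bb u$, we find that in $G$
$$
X_i^{(j)} = \kappa_{i,j} + \sum_{\bb u} \xi_{i,j,\bb u}, \qquad \kappa_{i,j} = \Big\lfloor 2^{-j\rho} \sum_{\bb u} w_{i,j,\bb u} \Big\rfloor .
$$
There are $O(1)$ carries $\kappa_{i,j}$, each taking $O(1)$ values. Split the average in \eqref{eq:inner} according to these values. Prescribing $\kappa_{i,j}$ confines the integer $\sum_{\bb u} w_{i,j,\bb u}$, which is $O(2^L)$, to an interval. Expand this condition into characters to a sufficiently large modulus of size $O(2^L)$. The total cost is a factor $L^{O(1)}$. Each character is a product of functions of at most $d < \abs{U}$ of the variables $y_u$, so it can be absorbed into the functions $\psi_u$ in \eqref{eq:box}.

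With the $\kappa_{i,j}$ now constant, it remains to examine the factors
$$
F_E\Big( \big( \kappa_{i,j} + \textstyle\sum_{\bb u} \xi_{i,j,\bb u} \big)_{j \in E} \Big).
$$
If $(i,E) \neq (1,E_0)$, pick $u \in U$ with $E_u = E$, and with $j_u \notin E$ in the case $i = 1$. By \eqref{eq:xi}, this factor does not depend on $y_u$. If $(i,E) = (1,E_0)$, then by \eqref{eq:xi} the $j$-th argument is a constant plus $\sum_{u \,:\, j_u = j} y_u$. Hence \eqref{eq:box} gives \eqref{eq:inner}.
\end{proof}

\section{Digit polynomials}\label{sec:digits}

We now study the digit polynomials $Q$ for which $A_{\bb s}(\chi_Q)$ is large. Note that $A_{\bb s}$ is defined through addition in $G$, with carries, while the degree of $Q$ refers to $\oplus$. Throughout this section $D$ is fixed, all digit polynomials have degree at most $D$, and $\rk = \rk_D$.

We use the following properties of the rank for $D \geq 2$; see \cite{Lov}. It is subadditive, it vanishes in degrees below $D$, and it does not increase when some variables are set to zero. It is bounded by the partition rank, so $\rk(Q) \leq D$ if some variable occurs in every monomial of $Q$. Also, $\rk(Q) \leq -2^D \log_2 \abs{\EE \chi_Q}$, by the monotonicity of the Gowers norms. Subadditivity clearly holds for $D = 1$ as well.

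For a set $S$ of positions, put $w_S(x) = (-1)^{\sum_{j \in S} x_j}$. For $\theta \in 2^{-\rho}\ZZ/\ZZ$, put
$$
\Omega(\theta) = \sum_{j \in [\rho]} \norm{2^j\theta}^2.
$$
Our first observation is that the derivatives of $\chi_Q$ can only have large Fourier coefficients where $\Omega$ is small. The use of Gowers norms on $\FF_2$ in its proof follows Viola and Wigderson \cite{VW}.

\begin{lemma}\label{lem:spectrum}
Let $g(x) = \prod_{i=1}^R \chi_{Q_i}(x + h_i)$ for $x \in G$, where $h_1,\dots,h_R \in G$. Then $\abs{\hat g(\theta)} \ll \exp(-c\,\Omega(\theta))$, where $c > 0$ and the implied constant depend only on $R$ and $D$.
\end{lemma}

\begin{proof}
Choose $\ell$ with $2^\ell \geq 2R$, and consider the positions $0 \leq j < \rho - \ell$ in one residue class modulo $\ell+1$. Call such a position $j$ \emph{active} for $x$ if the block $x_{j+1},\dots,x_{j+\ell}$ differs, for every $i$, from the bitwise complement of the corresponding block of $h_i$. For random $x$ these events are independent, and each has probability at least $1/2$.

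If $j$ is active, then the carry which leaves this block in the addition $x + h_i$ does not depend on the carry which enters it. Thus $x_j$ can only influence the digits of $x+h_i$ in positions $j,\dots,j+\ell$.

Condition on all digits of $x$ except the active ones, which remain independent and uniform. Each digit of each $x + h_i$ now depends on at most one active digit. Hence $g = \chi_{Q'}$ for a polynomial $Q'$ of degree at most $D$ in the active digits. Multiplication by $\chi_{Q'}$ preserves the Gowers $U^{D+1}$ norm with respect to $\oplus$. This norm dominates the mean, and it is multiplicative over tensor products. The conditional mean of $g(x)e(-\theta x)$ is therefore bounded by the product, over active $j$, of the $U^{D+1}(\FF_2)$ norms of the functions $x_j \mapsto e(-2^j\theta x_j)$. By direct computation, such a norm equals
$$
\Big( 1 - 2^{-D-1}\big(1 - \cos(2\pi 2^{j+D}\theta)\big) \Big)^{2^{-D-1}} \leq 1 - c_0\norm{2^{j+D}\theta}^2,
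$$
where $c_0 = c_0(D) > 0$. Averaging over the conditioning, we get
$$
\abs{\hat g(\theta)} \leq \prod_j \Big( 1 - \tfrac{c_0}{2} \norm{2^{j+D}\theta}^2 \Big),
$$
where $j$ runs over all of the positions under consideration. For a suitable residue class, we have $\sum_j \norm{2^{j+D}\theta}^2 \geq \Omega(\theta)/(\ell+1) - O(1)$.
\end{proof}

From now on, it is convenient to work with sequences of objects along which $\rho \to \infty$, while $\abs{E}$ and $\bb s$ stay bounded. We pass to subsequences without comment. The next lemma is a degree lowering argument in the spirit of Peluse \cite{Pel}; compare also \cite{FK}.

\begin{lemma}\label{lem:lowering}
Let $F = \chi_Q$ be a function on $G^E$. Suppose that $\abs{\bb s} \geq 3$ and $s_j \geq 2$, and let $\bb s'$ be obtained from $\bb s$ by decreasing $s_j$ by $1$. If $A_{\bb s}(F) \geq 2^{-o(\rho)}$, then $A_{\bb s'}(F) \geq 2^{-o(\rho)}$.
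\end{lemma}

\begin{proof}
Set aside two increments in direction $j$. Let $\zeta$ denote the other $\abs{\bb s} - 2$ increments, together with the coordinates other than the $j$-th. Let $g_\zeta \colon G \to \{\pm 1\}$ be the corresponding derivative of $F$, viewed as a function of the $j$-th coordinate. Then
$$
A_{\bb s}(F) = \EE_\zeta \sum_\theta \abs{\hat g_\zeta(\theta)}^4,
$$
and Lemma \ref{lem:spectrum} applies to each $g_\zeta$.

Let $\Theta = \{\theta : \Omega(\theta) \leq \eta\rho\}$. By Parseval's identity, the frequencies outside $\Theta$ contribute $O(\exp(-2c\eta\rho))$. This is $o(A_{\bb s}(F))$ if $\eta \to 0$ sufficiently slowly. Each change of digit in the binary expansion of $\theta$ contributes at least $1/16$ to $\Omega(\theta)$, so $\abs{\Theta} = 2^{o(\rho)}$. Hence, for some $\theta$,
$$
2^{-o(\rho)} \leq \EE_\zeta \abs{\hat g_\zeta(\theta)}^2 \leq \EE_{h \in G} \Big| \EE_{\zeta} \EE_{x \in G} g_\zeta(x) g_\zeta(x+h) \Big|.
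$$
The expression inside the absolute value has the form $A_{\bb s''}(\Delta_h F)$ with $\abs{\bb s''} = \abs{\bb s} - 2 \geq 1$, so it is non-negative. The right hand side is therefore equal to $A_{\bb s'}(F)$.
\end{proof}

We combine this with an idea of Bogdanov and Viola \cite{BV}: a biased polynomial can be recovered from its derivatives.

\begin{proposition}\label{prop:reduce}
Let $Q \neq 0$ be a digit polynomial on $G^E$, $E \neq \emptyset$, each of whose monomials meets every window in $E$. Suppose that $A_{(s,\dots,s)}(\chi_Q) \geq 2^{-o(\rho)}$, where $s \geq 2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\deg Q = 1$, then $Q$ has $o(\rho)$ variables.
\item If $\deg Q \geq 2$, then $\rk(Q) = o(\rho)$. Moreover, $\chi_Q = \sum_{Q'} c_{Q'} \chi_{Q'}$ with $\sum \abs{c_{Q'}} \leq 2^{o(\rho)}$, where each $Q'$ has lower degree than $Q$ and only involves variables of $Q$.
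\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\abs{E} \geq 2$, so that $\deg Q \geq 2$. Repeated use of Lemma \ref{lem:lowering} shows that $\beta = A_{(1,\dots,1)}(\chi_Q) \geq 2^{-o(\rho)}$. Let $\tilde Q(x,x')$ be the sum of the values of $Q$ at the $2^{\abs E}$ points obtained by taking each window either from $x$ or from $x'$. Then $\EE \chi_{\tilde Q} = \beta$ and $\deg \tilde Q \leq \deg Q$. The assumption on the monomials gives $\tilde Q(x,0) = Q(x)$. Consequently $\rk(Q) \leq \rk(\tilde Q) = o(\rho)$, and
$$
\chi_Q(x) = \beta^{-1} \EE_{y,y'} (-1)^{\tilde Q(x,0) + \tilde Q(x \oplus y,\, y')}.
$$
The exponent is $\partial_{(y,y')} \tilde Q$ evaluated at $(x,0)$, so it has lower degree than $Q$. This proves (b) in this case.

Suppose now that $\abs{E} = 1$. Lemma \ref{lem:lowering} gives $A_{(2)}(\chi_Q) \geq 2^{-o(\rho)}$, so $\abs{\hat\chi_Q(\theta)} \geq 2^{-o(\rho)}$ for some $\theta$. By Lemma \ref{lem:spectrum}, we have $\Omega(\theta) = o(\rho)$. Write
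$$
e(-\theta x) = \prod_{j \in [\rho]} \big( \alpha_j + \alpha_j'(-1)^{x_j} \big) = \sum_S c_S w_S(x),
$$
where $\abs{\alpha_j} \leq 1$ and $|\alpha_j'| \leq \pi\norm{2^j\theta}$. By the Cauchy-Schwarz inequality,
$$
\sum_S \abs{c_S} 2^{\abs S} \leq \exp\big( 2\pi\sqrt{\rho\,\Omega(\theta)} \big) = 2^{o(\rho)}.
$$
Hence there is a set $S$ such that $\beta = \EE \chi_Q w_S$ satisfies $\abs{\beta} \geq 2^{\abs S - o(\rho)}$. In particular $\abs{S} = o(\rho)$, and since $\beta \neq 0$, each position in $S$ is a variable of $Q$.

If $Q$ is linear, then $\beta \neq 0$ forces $\chi_Q = w_S$, which gives (a). Otherwise, put $\tilde Q = Q + \sum_{j \in S} x_j$. Then $\rk(Q) = \rk(\tilde Q) = o(\rho)$ and $\chi_Q(x) = \beta^{-1} \EE_y (-1)^{Q(x) + \tilde Q(x \oplus y)}$, which gives (b).
\end{proof}

Both main theorems will follow from the next inverse theorem.

\begin{proposition}\label{prop:inverse}
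Let $N \to \infty$ along a sequence. For each $N$, let $\cL$ be a linear functional such that $\abs{\cL(f)} \leq \norm{f}_*$ for all $f \colon \ZZ \to \RR$, and let $Q$ be a digit polynomial in $x_0,\dots,x_{L-1}$. Suppose that $\abs{\cL(\chi_Q)} \geq N^{-o(1)}$. Then, along a subsequence, $\rk(Q) = o(L)$, and there is a set $S$ of $o(L)$ variables of $Q$ such that $\abs{\cL(w_S)} \geq N^{-o(1)}$.
\end{proposition}

\begin{proof}
Call $Q'$ a \emph{successor} of $Q$ if it only involves variables of $Q$, and
$$
\rk(Q+Q') = o(L), \qquad \abs{\cL(\chi_{Q'})} \geq N^{-o(1)}.
$$
This relation is transitive. It is enough to find a successor of degree at most $1$ with $o(L)$ variables.

Say that $Q$ has \emph{spread} at most $\tau$ if, for some power of two $\rho_0 = o(L)$, each monomial of $Q$ meets at most $\tau$ windows of length $\rho_0$. Every $Q$ has spread at most $D$. Assuming that $Q$ has spread at most $\tau$, we construct a successor of spread at most $\tau - 1$ if $\tau \geq 2$, and a successor of the required final form if $\tau = 1$.

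Fix $0 < \e \leq 1/4$, and take $K \geq 1/\e$ large enough for Proposition \ref{prop:vN}. Let $\rho$ be a power of two with $K \leq \nu/\rho \leq 2K$. For large $N$, it is a multiple of $\rho_0$. Thus $Q = \sum_{\abs E \leq \tau} Q_E$, where $Q_E$ consists of the monomials which meet precisely the windows of length $\rho$ indexed by $E$.

Let $E_0$ be a set of $\tau$ indices, all $\e$-central, with $Q_{E_0} \neq 0$. Applying Proposition \ref{prop:vN} to $\chi_Q = \prod_E \chi_{Q_E}$, we get
$$
A_{(s,\dots,s)}(\chi_{Q_{E_0}}) \geq N^{-o(1)} = 2^{-o(\rho)}.
$$
If $\deg Q_{E_0} \geq 2$, then Proposition \ref{prop:reduce}(b) and the linearity of $\cL$ yield a successor in which $Q_{E_0}$ has been replaced by a polynomial of lower degree in the same variables. This only affects the parts $Q_E$ with $E \subset E_0$. After at most $D$ such steps, the part indexed by $E_0$ is zero or linear. The latter can only occur for $\tau = 1$, and then this part has $o(L)$ variables, by Propositions \ref{prop:vN} and \ref{prop:reduce}(a).

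Treat each of the boundedly many sets $E_0$ in turn. We arrive at a successor $Q'$ in which every monomial meeting $\tau$ windows meets a window that is not $\e$-central. When $\tau = 1$, we have to allow $o(L)$ linear monomials as exceptions.

Let $v$ be the number of variables of $Q'$ which lie in non-central windows, so that $v \ll \e L$. Split $\chi_{Q'}$ according to the values of these variables, and expand each of the $2^v$ indicator functions as an average of functions $\pm w_S$. We find a polynomial $Q''$, obtained from $Q'$ by substituting constants for these variables and then adding a linear form in them, such that
$$
\abs{\cL(\chi_{Q''})} \geq 2^{-v} N^{-o(1)}, \qquad \rk(Q' + Q'') \leq Dv.
$$
If $\tau \geq 2$, then each monomial of $Q''$ meets at most $\tau - 1$ windows of length $\rho \leq \e\nu$. If $\tau = 1$, then $Q''$ has degree at most $1$ and at most $v + o(L)$ variables. Letting $\e$ tend to $0$ sufficiently slowly along a subsequence, we obtain the desired successor.
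\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $X$ denote either $P(n)$ for a random $n<N$, or $P(p)$ for a random prime $p<N$. Put
$$
\cL(f) = \tfrac12 \Big( \EE f(X) - \EE_{x<2^L} f(x) \Big).
$$
If no $c > 0$ is admissible, then $\abs{\cL(\chi_Q)} \geq N^{-o(1)}$ along a sequence of $N$ and $Q$. Proposition \ref{prop:inverse} provides sets $S \subset [\e L, (1-\e)L)$ with $\abs{S} = o(L)$ and $\abs{\cL(w_S)} \geq N^{-o(1)}$. Since $\cL(1) = 0$, the set $S$ is not empty. Hence $w_S$ has mean zero, and
\begin{equation}\label{eq:contra}
\abs{\EE w_S(X)} \geq N^{-o(1)}.
\end{equation}
We will contradict this using Lemma \ref{lem:equi}, with $B = \floor{\e L}$ and $B_1 = \lceil (1-\e)L \rceil$.

First, $w_S$ has Fourier norm $N^{o(1)}$. To see this, cut the digits into $I = \lceil L/\ell \rceil$ blocks of a fixed length $\ell \geq 2$. Working modulo $2^{I\ell}$ does not change the Fourier norm. We have $\hat w_S(\theta) = \prod_{i<I} \psi_i(2^{i\ell}\theta)$, where $\psi_i$ is the normalised exponential sum of the factor of $w_S$ on the $i$-th block. Write $\theta = \sum_{i<I} k_i 2^{-(i+1)\ell}$ with $k_i \in [2^\ell]$, and sum over $k_0, k_1, \dots$ in this order. This bounds the Fourier norm by
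$$
\prod_{i<I} \ \sup_{\xi \in \RR} \sum_{k \in [2^\ell]} \abs{\psi_i(\xi + k/2^\ell)}.
$$
The $i$-th factor is at most $2^\ell$, and it is $O(\ell)$ if the block does not meet $S$. So the product is at most $(C\ell)^{I} 2^{\ell\abs S}$, with $C$ absolute. As $\ell$ can be arbitrarily large, the assertion follows.

Next, let $2^{-B_1} \leq \abs{\theta} \leq 2^{-B/4}$, so that $N^{-d+d\e} \ll \abs{\theta} \ll N^{-d\e/4}$. Put $g(n) = e(\theta P(n))$ and $\sigma = \e/16$. For the averages of type I, apply Lemma \ref{lem:Weyl} to the monomial $(\lambda\theta M^d) n^d$. For those of type II, remove the absolute value by the Cauchy-Schwarz inequality, which duplicates $n$, and apply Lemma \ref{lem:Weyl} to the monomial $\lambda\theta\, m_1^d n^d$. In both cases $\abs{\alpha} V \gg N^{d\e - d\sigma}$ and $\abs{\alpha} \ll N^{-d\e/8}$. Lemma \ref{lem:Vaughan} now gives $\EE e(\theta X) \ll N^{-c}$ for some $c > 0$. By Lemma \ref{lem:equi}, the average $\EE w_S(X)$ is bounded by a negative power of $N$, contrary to \eqref{eq:contra}.
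\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:systems}]
The indicator function of the solution set is the average of $\chi_Q$ over the linear span of $Q_1,\dots,Q_R$. By Theorem \ref{thm:A}, the proportion in question is $\beta + O(N^{-c'})$ for some $c' > 0$. If $\beta = 0$, then there are no solutions at all. Otherwise $\prod_i (1+Q_i)$ is a non-zero function of degree at most $DR$, so $\beta \geq 2^{-DR}$. This is at least $N^{-c'/2}$ when $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $X$ be as in the proof of Theorem \ref{thm:A}, and put $\cL(f) = \EE f(X)$. If no $c > 0$ is admissible, then there is a sequence of $N$ and $Q$ with $\rk(Q) \geq \delta L$ and $\abs{\cL(\chi_Q)} \geq N^{-o(1)}$. This contradicts Proposition \ref{prop:inverse}.
\end{proof}

\section{Closing remarks}\label{sec:end}

We have made no attempt to estimate the exponents in Theorems \ref{thm:A} and \ref{thm:B}. The modulus in Lemma \ref{lem:Haight} is a tower of exponentials whose height grows with $d$, and each element of $U$ costs one application of the Cauchy-Schwarz inequality. For this reason, the method does not reach degrees $D$ as large as a power of $\log L$. That range would be needed to show that perfect powers are pseudorandom for circuits of bounded depth with parity gates.

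The two halves of the argument differ in their generality. Proposition \ref{prop:vN} places no condition on the functions $F_E$ other than boundedness. On the other hand, Proposition \ref{prop:reduce} uses the fact that $\partial_h$ lowers the degree, and this is where the modulus has to match the base. Section \ref{sec:values} suggests no reason why other moduli, or real coefficients, should behave differently, and we expect the following to be true.

\begin{conjecture*}
Theorem \ref{thm:A} remains true with $e(Q)$ in place of $\chi_Q$, uniformly over all real polynomials $Q$ of degree at most $D$ in the digits $x_j$ with $\e L \leq j < (1-\e)L$.
\end{conjecture*}

\end{document}
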